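\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\setlist[enumerate]{label=\roman*),itemsep=0pt}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newcommand{\G}{\mathcal{G}}
\newcommand{\M}{\mathcal{M}}

\title{Islands in every minor-closed class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A $t$-island is a non-empty set of vertices, each of which has fewer than $t$ neighbours outside the set. Dvořák and Norin conjectured in 2017 that the graphs of a minor-closed class have $t$-islands of bounded size if and only if, for some $m$, the class contains neither $K_{t,m}$ nor the join of an $m$-vertex path with $t-1$ independent vertices. We prove this conjecture in a stronger form: such graphs contain linearly many disjoint $t$-islands. This determines the clustered list chromatic number and the bootstrap percolation threshold of every minor-closed class.

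The proof colours a vertex red if it sees too many apices, and moves the red vertices into vortices using the structure theorem for vertex sets of bounded bidimensionality. We then show that either the surface contains an island, or a strip along one of the vortices does.
\end{abstract}

\section{Introduction}

Greedy colouring is one of the simplest ways to turn the structure of a graph into an algorithm: remove a vertex of small degree, colour the rest, and put the vertex back. In \emph{clustered} colouring, where monochromatic components are only required to have bounded size, one removes a small set instead. Following Esperet and Ochem \cite{EO}, a \emph{$t$-island} in a graph is a non-empty vertex set $S$ in which every vertex has fewer than $t$ neighbours outside $S$. If every non-null subgraph of $G$ has a $t$-island with at most $C$ vertices, then $G$ can be coloured from any lists of size $t$ so that monochromatic components have at most $C$ vertices.

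Islands also govern \emph{bootstrap percolation}. Start with a set $Z$ of active vertices, and repeatedly activate a vertex with at least $t$ active neighbours. The set $Z$ \emph{$t$-percolates} if all vertices become active. This happens exactly when $Z$ meets every $t$-island.

Let $I_{t-1}+P_m$ be the graph consisting of a path on $m$ vertices and $t-1$ further vertices adjacent to the whole path. For large $m$, neither this graph nor $K_{t,m}$ has a small $t$-island, and both have a $t$-percolating set of size $t$. Dvořák and Norin \cite[Conjecture~4]{DN} conjectured that, in minor-closed classes, these two families are the only obstructions to small islands. They proved this for classes of bounded treewidth.

\textbf{Our main contribution.} We prove the conjecture for all minor-closed classes, together with its strengthening to percolation.

\subsection{Our result}

\begin{theorem}\label{thm:main}
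For all positive integers $t,m$ there is $\varepsilon>0$ such that every $n$-vertex graph with neither $K_{t,m}$ nor $I_{t-1}+P_m$ as a minor contains at least $\varepsilon n$ pairwise disjoint $t$-islands.
\end{theorem}

In particular, if the graph is non-null, one of these islands has at most $1/\varepsilon$ vertices. We make no attempt to estimate $\varepsilon$.

For a class $\M$, each of the following parameters is the least $t\geq1$ with the stated property.
\begin{itemize}[itemsep=0pt]
\item The \emph{clustered list chromatic number} $\chi^\ell_\star(\M)$: for some $C$, all graphs in $\M$ can be coloured from any lists of size $t$ with monochromatic components of size at most $C$.
\item The \emph{clustered colouring number} $\mathsf{col}_\star(\M)$: for some $C$, all non-null subgraphs of graphs in $\M$ have a $t$-island of size at most $C$.
\item The \emph{percolation threshold} $\mathsf{p}(\M)$: for some $\varepsilon>0$, every $t$-percolating set of a graph $G\in\M$ has at least $\varepsilon|V(G)|$ vertices.
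\end{itemize}

\begin{corollary}\label{cor:classes}
For every proper minor-closed class $\M$,
\[
\chi^\ell_\star(\M)=\mathsf{col}_\star(\M)=\mathsf{p}(\M)=\min\{t\geq1: K_{t,m}\notin\M \text{ and } I_{t-1}+P_m\notin\M\text{ for some }m\}.
\]
\end{corollary}

The upper bounds follow from Theorem~\ref{thm:main}. The lower bound on $\mathsf p$ was noted above, and the one on $\chi^\ell_\star\leq\mathsf{col}_\star$ is \cite[Corollary~6]{DN}.

\subsection{Related work, consequences, and applications}

\paragraph{Clustered colouring.}
Dvořák and Norin \cite{DN} proved Corollary~\ref{cor:classes} for classes of bounded treewidth, for graphs on a fixed surface, and for $K_h$-minor-free graphs with $h\leq9$. They announced the case of $K_h$-minor-free graphs for a sequel which, to our knowledge, has not appeared. Liu and Wood \cite{LW} obtained further list colouring results for bounded treewidth.

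The closest result for unbounded treewidth is due to Dujmović, Esperet, Morin, and Wood \cite{DEMW}. In their proof of the Clustered Hadwiger Conjecture they show that the graphs in Theorem~\ref{thm:main} are $t$-colourable with bounded clustering. That theorem concerns ordinary colourings and does not provide islands. Theorem~\ref{thm:main} implies it and extends it to arbitrary lists.

\paragraph{Excluding a single graph.}
Let $\mathsf{vc}(H)$ be the vertex cover number of $H$. Let $\mathsf{lf}(H)$ be the least number of vertices whose deletion turns $H$ into a disjoint union of paths.

\begin{corollary}
If $H$ has an edge, then on the class of $H$-minor-free graphs all three parameters equal $\max\{\mathsf{vc}(H),\mathsf{lf}(H)+1\}$.
\end{corollary}

Indeed, $H$ is a minor of some $K_{t,m}$ exactly when $\mathsf{vc}(H)\leq t$, and of some $I_{t-1}+P_m$ exactly when $\mathsf{lf}(H)\leq t-1$. For example, the value is $s+1$ for $H=K_{s,m}$ with $m\geq\max\{s,3\}$, and it is $h-1$ for $H=K_h$.

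\paragraph{Red vertices and apices.}
Our starting point is the work of Gorsky, Protopapas, and Wiederrecht \cite{GPW}, which builds on \cite{PTW,TW}. They show that a set of red vertices that roots no large grid minor can be confined to the apices and vortices of a near embedding. They apply this to the neighbourhood of an apex set. We use their local structure theorem, their idea of colouring neighbours of apices red, and their dichotomy that a long strip either contains a red minor or has a long part without red vertices. Confining neighbourhoods of apices to vortices goes back to Dvořák and Thomas \cite{DT}, whose theorem is the structural basis of \cite{DEMW}.

\subsection{Overview of our proof}

We show that percolating sets have linear size. There are four steps.

\begin{description}
\item[Step 1: Windows (Section~\ref{sec:windows}).] In a long sequence of nested separations, we find two such that no vertex between them has $t$ neighbours in their separators. This is the argument of \cite{DN} for bounded treewidth, arranged so that the required length is polynomial in the order of the separations.

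\item[Step 2: Vortices (Section~\ref{sec:vortex}).] This is the main new step. We surround each vortex by a tight nest of $r$ cycles. Either a large set in the surface has a small neighbourhood, or some strip along a vortex has a top side of length polynomial in $r$. Step~1 prevents percolation from entering such a strip from its ends. Euler's formula shows that percolation from the top decays exponentially as it crosses the nest. So the strip contains an island.

\item[Step 3: The local theorem (Section~\ref{sec:local}).] In a graph that cannot be split along a small separator, we colour red the vortices, the flaps, and the vertices with at least $t-3$ apex neighbours. The red set has bounded bidimensionality, so a second near embedding has no red vertices in its surface. Step~2 gives a large set without red vertices and with a small neighbourhood. The first embedding shows that this set is sparse enough to contain an island.

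\item[Step 4: Local to global (Section~\ref{sec:global}).] We split the graph along small separators and use induction.
\end{description}

\section{Preliminaries}

\subsection{Basics}

Fix $t$ and $m$, and let $\G$ be the class of graphs in Theorem~\ref{thm:main}. Its members are $K_h$-minor-free for $h=t+m$. Islands and percolating sets always refer to $t$. All constants may depend on $t$ and $m$. We write $N(S)$ for the set of vertices outside $S$ with a neighbour in $S$, and $N[S]=S\cup N(S)$.

\begin{observation}[{\cite[Lemma~21]{DN}}]\label{obs:sparse}
If fewer than $t|U|$ edges have an end in $U$, then $U$ contains an island. Indeed, a minimal subset of $U$ with this property is an island.
\end{observation}

\begin{proposition}[{Dvořák and Norin \cite[Theorem~16]{DN}}]\label{prop:DN}
Let $\M$ be a proper minor-closed class. Suppose that for some $\varepsilon>0$, every percolating set of every $G\in\M$ has at least $\varepsilon|V(G)|$ vertices. Then for some $\varepsilon'>0$, every $G\in\M$ has at least $\varepsilon'|V(G)|$ disjoint islands.
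\end{proposition}

\paragraph{Separations.}
We write a separation as a pair $(X^-,X^+)$ of vertex sets, with \emph{separator} $X=X^-\cap X^+$ and \emph{order} $|X|$. We put $(X^-,X^+)\leq(Y^-,Y^+)$ if $X^-\subseteq Y^-$ and $X^+\supseteq Y^+$.

A graph $G$ is \emph{$(q,k)$-unbreakable} if, for every set $X$ of at most $k$ vertices, some component of $G-X$ contains all but at most $q$ vertices of $G$. If $G$ has more than $2q$ vertices, this \emph{big component} is unique. If $G$ has more than $3q$ vertices, the big components define a tangle. A \emph{$\theta$-mesh} consists of $\theta$ disjoint horizontal paths and $\theta$ disjoint vertical paths that meet as in a grid, each intersection being a path. The tangle version of the Grid Theorem gives the following.

\begin{proposition}[{\cite{RST}; see also \cite[Proposition~6.1]{GPW}}]\label{prop:mesh}
For every $\theta$ there is $k$ such that every $(q,k)$-unbreakable graph $G$ with more than $3q$ vertices has a $\theta$-mesh with the following property. Whenever $|X|<\theta$, every horizontal or vertical path that avoids $X$ lies in the big component of $G-X$.
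\end{proposition}

\subsection{Near embeddings}

The \emph{bidimensionality} of a set $R\subseteq V(G)$ is the largest $b$ such that $G$ has a model of the $(b\times b)$-grid in which every branch set meets $R$.

A \emph{rendition} distributes a graph over disks in a surface, called \emph{cells}. Cells meet only in finitely many boundary points, called \emph{nodes}. Nodes are vertices of the graph, and a vertex shared by two cells is a node of both. A cell with more than three nodes is a \emph{vortex}. A mesh is \emph{grounded and flat} if none of its cycles lies in a single cell and the cells it uses lie in a disk without vortices. Linear decompositions are described in N1 below.

\begin{proposition}[{Gorsky, Protopapas, and Wiederrecht \cite[Theorem~5.1 and Lemma~3.5]{GPW}}]\label{prop:GPW}
For every $b$ there is $a$ such that for every $w$ there is $\theta$ with the following property. Let $G$ be $K_h$-minor-free, let $R\subseteq V(G)$ have bidimensionality at most $b$, and let $M$ be a $\theta$-mesh in $G$. Then one of the following holds.
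\begin{enumerate}
\item There is a set $X$ with $|X|<h$ such that the component of $G-X$ containing a horizontal path of $M$ is disjoint from $R$.
\item For some set $A$ with $|A|\leq a$, the graph $G-A$ has a rendition in a surface of Euler genus at most $a$. It has at most $a$ vortices, which are pairwise disjoint and have linear decompositions of adhesion at most $a$. A $w$-submesh of $M$ is grounded and flat. No node and no vertex of a non-vortex cell belongs to $R$.
\end{enumerate}
\end{proposition}

It is important that $a$ does not depend on $w$. We now extract the information that we need.

Let $G$ be $(q,w)$-unbreakable with more than $3q$ vertices, and let $w>a\geq1$. An \emph{$(a,w)$-near embedding} of $G$ consists of the following objects:
\begin{itemize}[itemsep=0pt]
\item a set $A$ of at most $a$ \emph{apices}, where $G_A$ denotes the big component of $G-A$;
\item a compact connected surface $\Sigma$ of Euler genus at most $a$, with at most $a$ boundary components, called \emph{cuffs};
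\item a loopless multigraph $\Gamma$ drawn in $\Sigma$, whose vertices (the \emph{nodes}) are vertices of $G_A$, and which meets the cuffs only in nodes;
\item pairwise disjoint subgraphs of $G_A$, one for each cuff, called \emph{vortices}.
\end{itemize}
The \emph{flaps} are the components left after deleting all nodes and vortices from $G_A$. We require three properties.
\begin{description}
\item[N1] The nodes in a vortex are exactly the nodes $u_1,\dots,u_\ell$ on its cuff, listed in cyclic order, and $\ell\geq1$. The vortex has a path-decomposition $(B_1,\dots,B_\ell)$ of adhesion at most $a$ with $u_j\in B_j$. We put $B_{\ell+1}=\emptyset$.
\item[N2] The neighbours of a flap in $G_A$ are at most three nodes, and they are pairwise adjacent in $\Gamma$. Every edge of $G_A$ with no end in a flap belongs to a vortex or to $\Gamma$. The ends of every edge of $\Gamma$ are adjacent in $G$ or have neighbours in a common flap.
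\item[N3] There are $w$ disjoint cycles in $\Gamma$ that bound nested disks in the interior of $\Sigma$. Whenever $|X|<w$, the big component of $G-X$ contains the vertex sets of all but at most $|X|$ of these cycles.
\end{description}

\begin{corollary}\label{cor:embed}
For every $b$ there is $a$ such that for every $w>a$ there is $k$ with the following property. Every $K_h$-minor-free $(q,k)$-unbreakable graph with more than $3q$ vertices has an $(a,w)$-near embedding. Moreover, if $R$ has bidimensionality at most $b$ and $|R|>q$, we can choose it so that no node and no vertex of a flap belongs to $R$.
\end{corollary}

\begin{proof}
Assume $b\geq h$. Apply Proposition~\ref{prop:GPW}, with $20w$ in place of $w$, to a mesh from Proposition~\ref{prop:mesh}. For the first statement, let $R$ consist of $h$ vertices on distinct horizontal paths. For both statements, outcome i) is then impossible.

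In outcome ii), remove the interiors of the vortex cells to obtain cuffs. Inside every other cell, draw an edge between two of its nodes whenever the cell contains a path between them with no internal node. Restrict everything to $G_A$, as described after this proof. This gives N1 and N2.

The flat mesh has a $4w$-submesh whose concentric cycles bound nested disks. Its $w$ outermost cycles give cycles of $\Gamma$. Each of them meets at least $w$ vertical paths of the original mesh. So if $|X|<w$, each one that avoids $X$ lies in the big component of $G-X$. This gives N3.
\end{proof}

\paragraph{Adding apices.}
To make a set $X$ of vertices into apices, we add to $A$ both $X$ and the neighbours of all flaps that meet $X$. We then restrict everything to the new big component. The bag of a lost cuff node is merged into a neighbouring bag. A cuff that loses all its nodes is closed with a disk; its vortex then has no vertex in the big component. This adds at most $4|X|$ apices, or $|X|$ if $X$ meets no flap. It does not increase the adhesion, and it decreases $w$ by at most the new size of $A$.

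\section{A window lemma for nested separations}\label{sec:windows}

\begin{lemma}\label{lem:tracks}
Consider at most $p$ disjoint paths in a graph $G\in\G$, where single vertices count as paths. At most $m(p+1)p^t$ vertices have neighbours on $t$ different paths.
\end{lemma}

\begin{proof}
Otherwise there are $m$ vertices that have neighbours on the same $t$ paths, and that either lie on no path or all lie on the same path $Q$. In the first case, contracting the $t$ paths gives $K_{t,m}$. In the second, contract $t-1$ of them other than $Q$, and contract $Q$ onto the $m$ vertices. This gives $I_{t-1}+P_m$.
\end{proof}

\begin{lemma}\label{lem:window}
For every $e$ there is a non-decreasing polynomial $\varphi_e$ with the following property. Let $G\in\G$, let $A\subseteq V(G)$, and let $G'$ be a subgraph of $G-A$. Let $(X_0^-,X_0^+)\leq\dots\leq(X_s^-,X_s^+)$ be separations of $G'$ of order at most $p+e$, where $s\geq\varphi_e(p+|A|)$. Suppose that
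\begin{itemize}[itemsep=0pt]
\item every edge of $G[V(G')]$ that is missing from $G'$ has both ends in $X_0\cup X_s$, and
\item there is a set $\Lambda$, containing every vertex that lies in two of the separators, such that $G'-\Lambda$ has $p$ disjoint $X_0$-$X_s$-paths.
\end{itemize}
Then there are an index $i$ and two separations of $G'$ of order at most $p+e$ with
\[
(X_0^-,X_0^+)\leq(Y^-,Y^+)\leq(X_i^-,X_i^+)\leq(X_{i+5}^-,X_{i+5}^+)\leq(Y'^-,Y'^+)\leq(X_s^-,X_s^+)
\]
such that no vertex of the \emph{window} $W=V(G')\setminus(Y^-\cup Y'^+)$ has $t$ neighbours in $A\cup Y\cup Y'$.
\end{lemma}

\begin{proof}
Let $\mu$ be the bound of Lemma~\ref{lem:tracks} for $p+e+|A|$ paths. Let $L$ be a sufficiently large polynomial in $\mu$, depending on $e$, and assume $s\geq L^{e+1}$.

The \emph{capacity} of an interval $[i,j]$ is the maximum number of disjoint $X_i$-$X_j$-paths in $G'$. It lies between $p$ and $p+e$, and it does not decrease on passing to a subinterval. Divide $[0,L^{e+1}]$ into $L$ intervals of equal length. If one of them has larger capacity, continue with that one. After at most $e$ repetitions we have an interval whose $L$ parts all have the same capacity as the interval itself.

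Let $\mathcal Q$ be a maximum set of disjoint paths across this interval. By Menger's Theorem, each part contains a separation of order $|\mathcal Q|$, lying between the separations at its ends. Its separator has exactly one vertex on each path of $\mathcal Q$.

Keep the separations of every sixth part. Each separator meets the $p$ paths of $G'-\Lambda$, so it has at most $e$ vertices in $\Lambda$. A vertex in two of the kept separators lies in at least two of the sets $X_i$, and hence in $\Lambda$. The Sunflower Lemma \cite{ER}, applied to the intersections with $\Lambda$, therefore gives separators $Y_0,\dots,Y_{3\mu+3}$, in this order, whose pairwise intersections all equal one set $K$.

The $\mu+1$ windows between $Y_{3l}$ and $Y_{3l+3}$ are disjoint. Regard the vertices of $A$ as further paths of $\mathcal Q$. By Lemma~\ref{lem:tracks}, in one of these windows no vertex has neighbours on $t$ different paths. Let $Y=Y_{3l}$ and $Y'=Y_{3l+3}$ be its separators.

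Suppose a vertex $v$ of this window has a neighbour in $Y\setminus K$ and a neighbour in $Y'\setminus K$. These neighbours lie strictly on opposite sides of both $Y_{3l+1}$ and $Y_{3l+2}$. So $v\in Y_{3l+1}\cap Y_{3l+2}=K\subseteq Y$, a contradiction. Hence the neighbours of $v$ in $A\cup Y\cup Y'$ all lie in $A\cup Y$ or all lie in $A\cup Y'$. They are on different paths, so there are fewer than $t$ of them.
\end{proof}

\section{A vortex theorem for percolating sets}\label{sec:vortex}

In this section we assume $t\geq4$. We prove the following.

\begin{theorem}\label{thm:vortex}
For every $a$ there is $w$ such that for every $q$ there is $\gamma>0$ with the following property. Let $G\in\G$ be a $(q,w)$-unbreakable graph on $n$ vertices with an $(a,w)$-near embedding and a percolating set $Z$ of size less than $\gamma n$. Then there is a set $U$, consisting of nodes and vertices of flaps, with $|U|\geq\gamma n$ and $|N(U)|\leq|U|/100$.
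\end{theorem}

We first fix the constants. Put $e=a+4$ and $c=36e+34$. For an integer $r$, put
\[
a'=a+2a(2r+2a+10),\qquad s=\lceil\varphi_e(r+a')\rceil+5,\qquad \tau=1200r(s+1).
\]
These grow polynomially with $r$. So we can fix $r>2c+5$ such that
\begin{equation}\label{eq:r}
(13/12)^{r-2c-5}>6\tau+c .
\end{equation}
Let $w$ be sufficiently large in terms of $a$ and $r$. Since $Z$ is non-empty, $n>1/\gamma$. So we may assume that $n$ is large in terms of $a$ and $q$. The notation $O_q$ and $\Omega_q$ hides constants depending on $a$ and $q$.

\subsection{Nests and columns}

The next lemma uses the standard method of cutting a surface along short curves and then peeling off concentric cycles; compare \cite{DKMW} and \cite[Section~5.5]{MT}.

\begin{lemma}\label{lem:nest}
We may modify the near embedding, without creating new nodes or flaps or increasing the genus or adhesion, so that $|A|\leq a'$, there are at most $2a$ cuffs, and the following hold.
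\begin{enumerate}
\item For each cuff there are disjoint cycles $C_1,\dots,C_{r+2}$ in $\Gamma$ that bound increasing annuli with the cuff. Annuli of different cuffs are disjoint.
\item Each node of $C_j$ has a \emph{column}. This is a curve from the node to the cuff that meets $\Gamma$ only in one node of each of $C_j,\dots,C_1$ and in one cuff node, its \emph{foot}. Two columns that meet continue together to the same foot.
\item If $|X|\leq a'+2(r+a+3)$, then at most $q$ vertices belong to $X$ or are separated by $X$ from all nodes outside the annuli.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a point $o\notin\Gamma$ in the innermost disk from N3. An \emph{arc} is a simple curve in $\Sigma-o$ that meets the cuffs exactly in its two ends. It is \emph{short} if it is disjoint from $\Gamma-X$ for some set $X$ of at most $2r+10$ nodes. It is \emph{trivial} if it cuts off a disk not containing $o$.

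\textbf{Step 1: Cutting.} Suppose some short arc is not trivial. Add $X$ to the apices. For each end of the arc, also add $B_j\cap B_{j+1}$, where the end is $u_j$ or lies between $u_j$ and the next cuff node. Cut $\Sigma$ along the arc and keep the component containing $o$. The big component lies entirely on this side, since it contains one of the cycles around $o$. The vortices fall into disjoint parts along the cut cuffs. We concatenate the parts that lie on the same new cuff, which does not increase the adhesion.

Cutting raises the Euler characteristic by one. A discarded component is not a disk, so its characteristic is at most zero. Initially the characteristic is at least $2-2a$. Hence after at most $2a$ steps every short arc is trivial, and there are at most $2a$ cuffs and $a'$ apices. The number of cycles lost from N3 is bounded in terms of $a$ and $r$.

\textbf{Step 2: Levels.} The graph $\Gamma\cup\partial\Sigma$ is connected, because $G_A$ is connected. Fix a cuff and give its nodes \emph{level} $0$. A face of $\Gamma\cup\partial\Sigma$ has level $j$ if the least level of an incident node is $j$. A node has level $j+1$ if it has no smaller level and is incident with a face of level $j$.

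Let every node of positive level choose an incident face of the previous level, and let every face choose an incident node of its own level. Drawing these choices through one point in each face gives a forest rooted on the cuff.

Two root paths starting at level at most $r+2$, joined through a node or a face, can be perturbed into a short arc. Therefore no node has level at most $r+2$ for two different cuffs. Also, every face of level at most $r+1$ is an open disk. Otherwise it would contain a non-separating closed curve, and together with a root path this would give a non-separating short arc.

\textbf{Step 3: The cycles.} Add the closed faces of level at most $r+1$ to the cuff one at a time, in order of level. Initially a neighbourhood of the union is an annulus. A new face is attached to it in one place. Each further contact of this face, with earlier faces or with itself, adds a band whose core extends along root paths to a short arc. This arc is trivial, so filling in the disk that it cuts off gives an annulus again. The annulus contains no other cuff. It does not contain $o$, which is surrounded by more than $r+3$ disjoint cycles.

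For $1\leq j\leq r+2$, let $D_j$ be the union of the closed faces of level less than $j$. Let $C_j$ be the closed walk bounding the component of $\Sigma-D_j$ that contains $o$. All nodes of $C_j$ have level $j$. If $C_j$ visited a node $x$ twice, a closed curve through $x$ and that component would separate some face of $D_j$ from the cuff, within the annulus. But the root path of this face stays in $D_j$ and avoids $x$. So $C_j$ is a cycle.

The root paths of its nodes are the columns. Such a path must cross $C_i$ for every $i\leq j$, and it can do so only at its node of level $i$. This proves i) and ii). All but the outermost $r+3$ remaining cycles from N3 lie outside the annuli, which proves iii).
\end{proof}

The \emph{cut} of a column with foot $u_j$ consists of its nodes and the set $B_j\cap B_{j+1}$. Consider the region between two columns starting on the same cycle $C_i$. By N1 and N2, a path in $G-A$ from a node in this region to a node outside it must meet one of the two cuts, or a node of $C_i$ in the region. So Lemma~\ref{lem:nest}\,iii) gives the following.

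\begin{observation}\label{obs:cone}
The closed region between the columns of two consecutive nodes of $C_i$ contains at most $q$ nodes.
\end{observation}

\subsection{Towards a blank stretch}

From now on, a \emph{foot} means the foot of a column starting on $C_r$. We fix one such column for each foot. Columns with different feet are disjoint.

A \emph{stretch} consists of $s+1$ consecutive feet $u_{j_0},\dots,u_{j_s}$ of one cuff, with $j_0<\dots<j_s$, and their columns $K_0,\dots,K_s$. Its \emph{rectangle} is the closed region between $K_0$, $K_s$, the cuff, and $C_r$ that contains all these columns. Its \emph{top} is the set of nodes of $C_r$ in the rectangle.

Divide the feet of each cuff into disjoint stretches, leaving at most $s$ feet per cuff unused. The resulting rectangles are disjoint. A stretch is \emph{blank} if every node of its rectangle on or between $C_4$ and $C_r$ has at most $t-4$ neighbours in $A$ and no neighbour in a flap.

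The next lemma follows the treatment of red transactions in \cite[Lemmas~4.3 and~4.4]{GPW}.

\begin{lemma}\label{lem:blank}
All but $3|Z|+O_q(1)$ of the stretches are blank.
\end{lemma}

\begin{proof}
Call a node \emph{red} if it has at least $t-3$ neighbours in $A$, or is adjacent to a flap with at least $t-3$ neighbours in $A$. A flap disjoint from $Z$ is not an island. So one of its vertices has $t$ neighbours outside the flap, and at least $t-3$ of these are apices. Thus, with at most $3|Z|$ exceptions, every node adjacent to a flap is red. It suffices to show that only $O_q(1)$ rectangles contain a red node on or between $C_4$ and $C_r$.

Fix a cuff; we may assume that it has many nodes in terms of $q$. By Observation~\ref{obs:cone}, we can use columns starting on $C_{r+2}$ to divide the largest annulus into \emph{blocks}, each with more than $q$ but only $O_q(1)$ cuff nodes. Each block meets $O_q(1)$ rectangles.

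Every block contains a \emph{rung}: a path in $\Gamma$ from $C_1$ to $C_{r+2}$ that is internally disjoint from these cycles and avoids both columns of the block. Otherwise $A$ and the cuts of the two columns would separate more than $q$ cuff nodes from the nodes outside the annuli, contrary to Lemma~\ref{lem:nest}\,iii).

Suppose that sufficiently many blocks, in terms of $a'$, contain a red node on or between $C_4$ and $C_r$. Then we can choose $m$ of them, in order and pairwise separated by at least two blocks, whose red nodes $x_1,\dots,x_m$ are witnessed by the same $t-3$ apices. Let $M_i$ be the vertex set of the union of
\begin{itemize}[itemsep=0pt]
\item the parts of $C_2,\dots,C_{r+1}$ in the $i$th chosen block,
\item the interior of a rung of this block,
\item a shortest path in $\Gamma$ from $x_i$ to $C_4\cup\dots\cup C_r$, which stays in the block, and
\item if $i<m$, the interior of the part of $C_2$ leading to the next chosen block.
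\end{itemize}
The sets $M_1,\dots,M_m,V(C_1),V(C_{r+2})$ form a model of $I_2+P_m$ in $\Gamma$.

Choose a spanning tree in each branch set. For each edge of $I_2+P_m$, choose one connecting edge on a rung or on $C_2$. The union of these trees and edges has no triangle. So by N2, each flap is needed to realise at most two of its edges, and two such edges share an end. Contracting each needed flap into such an end turns the model into one in $G-A$.

If $x_i$ is red because of a flap, the neighbours of this flap lie on or between $C_3$ and $C_{r+1}$, in the $i$th chosen block or an adjacent block. Those used by the model all belong to $M_i$, so we may add the flap to $M_i$. Now the $t-3$ apices complete a model of $I_{t-1}+P_m$, a contradiction.
\end{proof}

\subsection{An island in a blank stretch}

Fix a blank stretch with top $T$. For $j\leq r$, let $Q_j$ be the part of $C_j$ in its rectangle. Let $G'$ be the subgraph of $G$ formed by
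\begin{itemize}[itemsep=0pt]
\item the nodes of the rectangle outside $T$, with the edges of $G$ between them that are drawn in the rectangle,
\item the bags $B_j$ with $j_0<j\leq j_s$, with the vortex edges inside them, and
\item the flaps adjacent to a node of the rectangle not on $K_0\cup K_s$, with their incident edges in $G_A$.
\end{itemize}
The neighbours of each such flap lie between two consecutive columns, and we place the flap there. We place $B_j$ between $K_{i-1}$ and $K_i$ if $j_{i-1}<j\leq j_i$. This gives nested separations of $G'$ whose separators $X_0,\dots,X_s$ are the cuts of $K_0,\dots,K_s$, each without its node in $T$. Their order is at most $r+a$.

The \emph{interior} of the stretch is $V(G')\setminus(X_0\cup X_s)$. Every edge of $G$ at an interior vertex belongs to $G'$ or has its other end in $A\cup T$. Different stretches have disjoint interiors.

\begin{lemma}\label{lem:island}
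If $|T|\leq\tau$, then the interior of the stretch contains an island.
\end{lemma}

\begin{proof}
Suppose not. Since the stretch is blank, $Q_4,\dots,Q_{r-1}$ are paths in $G'$. Apply Lemma~\ref{lem:window} with these $p=r-4$ paths, with $e=a+4$, and with the vertex set of the vortex as $\Lambda$. We obtain separators $Y,Y'$ and a window $W$ such that
\begin{equation}\label{eq:W}
N(W)\subseteq A\cup Y\cup Y'\cup T,\quad\text{and no vertex of $W$ has $t$ neighbours in $A\cup Y\cup Y'$.}
\end{equation}
Four of the columns lie strictly between the two separations, except possibly for their feet and tops. So each of $Q_4,\dots,Q_{r-1}$ has at least four nodes in $W$.

\textbf{Step 1: Percolation from the top.} Call a node of the rectangle \emph{high} if it lies strictly between $Q_4$ and $Q_r$. Starting with $W$, repeatedly delete a high node that has at least $t$ neighbours outside the current set. Let $J$ be the set of deleted nodes and let $W'=W\setminus J$. We record three facts.
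\begin{enumerate}[label=(\alph*)]
\item Every node of $J$ is joined by edges drawn in the rectangle to at least four nodes that belong to $Y\cup Y'\cup T$ or were deleted earlier. This holds because the stretch is blank.
\item Every high node of $W'$ is joined to $Q_4$ by a path in $W'$ consisting of nodes. Otherwise its component in $G[W']$ would consist of high nodes and would be an island.
\item The set $J$ meets each of $Q_5,\dots,Q_{r-1}$.
\end{enumerate}
To see (c), note that by \eqref{eq:W} every node of $J$ has a neighbour that is in $T$ or was deleted earlier. So every node of $J$ is joined to $T$ through $J$, and it suffices to show that $J$ meets $Q_5$. If it does not, then $J$ lies strictly between $Q_5$ and $Q_r$. The vertices of $W'$ that are not high then have no neighbour in $J\cup T$. By \eqref{eq:W} and the definition of $J$, the non-empty set $W'$ is an island, a contradiction.

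\textbf{Step 2: Counting edges.} For $5\leq j\leq r$, let $J_j$ be the set of nodes of $J$ strictly between $Q_4$ and $Q_j$, and put $F(j)=|J_j|$. Put $f(j)=|J\cap V(Q_j)|$ for $j<r$, and $f(r)=|T|$. We claim that
\begin{equation}\label{eq:decay}
F(j)\leq 6f(j)+c .
\end{equation}

Call an index $i$ with $4<i<j$ \emph{regular} if $Q_i$ has exactly one node $y_i$ in $Y$ and exactly one node $y_i'$ in $Y'$. The part of $Q_i$ strictly between these two nodes is then its intersection with $W$. Let $x$ be the number of regular indices, and let $x'$ be the number of those for which $Q_i$ meets $W'$.

Both $Y$ and $Y'$ have at most $p+e$ vertices, and both meet each of the $p$ paths. So $j-5\leq x+2e$, and $Y\cup Y'$ has at most $2(j-3)+2e\leq2x+6e+4$ nodes on or between $Q_4$ and $Q_j$.

We build a simple plane graph. Its vertices are these nodes, the set $J_j$, the $f(j)$ nodes counted on $Q_j$, and three new vertices. The new vertices $z_L,z_R,z_B$ are placed to the left of $K_0$, to the right of $K_s$, and below $Q_4$. There are four kinds of edges.
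\begin{itemize}
\item For each node of $J_j$, take four edges given by (a). These $4F(j)$ edges are distinct, since each belongs to its end that was deleted later.
\item For each regular $i$, join $y_i$ to $z_L$ and $y_i'$ to $z_R$ along the two outer parts of $Q_i$. This gives $2x$ edges.
\item Join consecutive neighbours of $z_L$, by drawing an edge alongside their two edges to $z_L$. Do the same at $z_R$. This gives at least $2(x-1)$ edges. They are new, since they have no end in $J$.
\item Join $z_B$ to the nodes of $Q_4$ in $W'$. By (b), we can contract these nodes and all high nodes of $W'$ into $z_B$. Suppose $i$ is regular and $Q_i$ meets $W'$. The node before its first node in $W'$ and the node after its last one are then two distinct neighbours of $z_B$. This gives $2x'$ edges.
\end{itemize}
The graph has at most $F(j)+f(j)+2x+6e+7$ vertices. Euler's formula gives
\[
4F(j)+4x-2+2x'\leq 3\big(F(j)+f(j)+2x+6e+7\big)-6,
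\]
that is, $F(j)\leq3f(j)+2(x-x')+18e+17$. Each of the $x-x'$ regular paths that miss $W'$ has at least four nodes in $J_j$. Hence $2(x-x')\leq F(j)/2$, and \eqref{eq:decay} follows.

\textbf{Step 3: Exponential growth.} For $j<r$ we have $F(j+1)\geq F(j)+f(j)$. By (c), $F(2c+5)\geq2c$. For $2c+5\leq j<r$, inequality \eqref{eq:decay} gives $f(j)\geq F(j)/12$. Therefore $F(r)\geq(13/12)^{r-2c-5}$. But $F(r)\leq6\tau+c$ by \eqref{eq:decay}, contrary to \eqref{eq:r}.
\end{proof}

\subsection{The proof of Theorem~\ref{thm:vortex}}

By Lemma~\ref{lem:nest}\,iii), every bag has at most $q$ vertices. For the same reason, the flaps with any one neighbourhood in $\Gamma$ have at most $q$ vertices in total. A graph of bounded genus has bounded degeneracy, and hence only linearly many cliques of size at most three. So there are $\Omega_q(n)$ nodes.

A \emph{cone} is the closed region between the columns of two consecutive nodes of some $C_r$, provided that it contains a segment of the cuff of positive length. Let $\nu$ be the total number of feet. There are $\nu$ cones, and they contain all cuff nodes.

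Let $U$ consist of the nodes that lie in no cone, together with the flaps adjacent to such nodes. Every vertex of $N(U)$ is an apex or lies on a column bounding a cone. So
\[
|N(U)|\leq a'+2(r+1)\nu .
\]
By Observation~\ref{obs:cone}, there are at most $|U|+q\nu$ nodes. If $|U|\geq100(a'+2(r+1)\nu)$, it follows that $|U|=\Omega_q(n)$, and $U$ is the required set.

Otherwise $\nu=\Omega_q(n)$. A cone contains at most two nodes of the cycles $C_r$. So these cycles have at most $|U|+2\nu\leq300r\nu$ nodes in total, since $\nu$ is large. There are at least $\nu/(2s+2)$ stretches, and their tops are disjoint. Hence at least half of them, which is $\Omega_q(n)$ many, have a top of size at most $\tau$.

By Lemma~\ref{lem:blank}, all but $4|Z|+O_q(1)$ stretches are blank and have no vertex of $Z$ in their interior. If $\gamma$ is small enough, one of these has a top of size at most $\tau$. Lemma~\ref{lem:island} then gives an island disjoint from $Z$. This is impossible, since $Z$ percolates. \qed

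\section{A local theorem for percolating sets}\label{sec:local}

\begin{theorem}\label{thm:local}
There is $k$ such that for every $q$ there is $\delta>0$ with the following property. In every $(q,k)$-unbreakable graph $G\in\G$, every percolating set has at least $\delta|V(G)|$ vertices.
\end{theorem}

Suppose that $G$ has $n$ vertices and a percolating set $Z$ with $|Z|<\delta n$. As before, we may assume that $n$ is large in terms of $q$. If $t\leq3$, then $I_{t-1}+P_m$ is planar, and Proposition~\ref{prop:mesh} already gives a contradiction for large $k$. So let $t\geq4$. The constants below are chosen in the order $a_1,b,a_2,a,w,k$, and none of them depends on $q$.

\subsection{The red vertices}

By Corollary~\ref{cor:embed}, $G$ has an $(a_1,3a_1+2)$-near embedding. We call it the \emph{first embedding}, and denote its apex set by $A_1$ and its drawn graph by $\Gamma_1$. Its \emph{core} consists of the nodes and the vertices that lie in at least two bags.

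The \emph{pieces} are the components left after deleting the core from $G_{A_1}$. Each piece is a flap or lies in one bag. So it has at most $2a_1+1$ neighbours in the core, and by N3 it has at most $q$ vertices.

Let $G^*$ be obtained from $G_{A_1}$ by contracting every piece that is disjoint from $Z$ to a single vertex. Let $R=R_1\cup R_2\subseteq V(G^*)$, where
\begin{itemize}[itemsep=0pt]
\item $R_1$ consists of the contracted flaps and the nodes with at least $t-3$ neighbours in $A_1$, and
\item $R_2$ consists of the core vertices and the contracted pieces that lie in vortices.
\end{itemize}
Every contracted vertex belongs to $R$. A contracted flap was not an island, so it too had at least $t-3$ neighbours in $A_1$.

\begin{lemma}\label{lem:bidim}
The bidimensionality of $R$ in $G^*$ is at most a constant $b$.
\end{lemma}

\begin{proof}
Divide a large grid model whose branch sets meet $R$ into square subgrids. Either all branch sets of some subgrid meet $R_1$, or every subgrid meets $R_2$. So it suffices to treat $R_1$ and $R_2$ separately.

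Consider a large grid model whose branch sets meet $R_1$. In an inner row, $m$ branch sets see the same $t-3$ apices. Contract this row onto these $m$ branch sets, and contract each of the two adjacent rows to a vertex. With the apices, this gives $I_{t-1}+P_m$ as a minor of $G$, a contradiction.

The bound for $R_2$ is essentially due to Thilikos and Wiederrecht \cite{TW}; we include the argument. Consider a grid model whose branch sets meet $R_2$. After contracting $2\times2$ subgrids, every branch set contains a core vertex of a vortex. Let $G^\circ$ be the graph on the core obtained from $\Gamma_1$ by making the core vertices of each bag a clique. The neighbourhood of every piece is a clique in $G^\circ$. So restricting the branch sets to the core gives a grid model in $G^\circ$.

Every node in a branch set is joined to a cuff node by a path of $\Gamma_1$ inside that branch set. Contract a forest of such paths onto the cuff nodes, and delete all other nodes not on a cuff. The grid remains a minor, and all remaining nodes lie on cuffs.

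To the drawn graph add a cycle along each cuff, and a new vertex in each cuff adjacent to all its nodes. The result has Euler genus at most $a_1$, and each of its components has radius at most $3a_1$. So it has bounded treewidth \cite{Epp}. In a tree-decomposition of it, replace every cuff node $u_j$ by the at most $2a_1+1$ core vertices of $B_j$. Consecutive cuff nodes are adjacent, so this gives a tree-decomposition of bounded width of a graph containing the grid as a minor. Hence the grid has bounded order.
\end{proof}

\subsection{A second embedding}

\begin{lemma}\label{lem:U}
If $k$ is large enough and $\delta$ is small enough in terms of $q$, then there is a set $U\subseteq V(G^*)\setminus R$ of size $\Omega_q(n)$ with $|N_G(U)|\leq|U|/100$.
\end{lemma}

\begin{proof}
If $|R|\leq q$, then $U=V(G^*)\setminus R$ omits at most $q^2+q$ vertices of $G$, and we are done. So assume $|R|>q$.

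The graph $G^*$ is $K_h$-minor-free and has at least $(n-q)/q$ vertices. It is $(q,k^*)$-unbreakable for $k^*=\lfloor(k-a_1)/(2a_1+1)\rfloor$. To see this, take a set $X^*$ of at most $k^*$ vertices of $G^*$. Replace each contracted vertex in it by its neighbours, add $A_1$, and delete the resulting set from $G$. The image of the big component is connected in $G^*-X^*$ and omits at most $q$ vertices.

By Lemma~\ref{lem:bidim} and Corollary~\ref{cor:embed}, $G^*$ has an $(a_2,w_2)$-near embedding in which no node and no vertex of a flap belongs to $R$. Here $w_2$ can be made as large as we wish by increasing $k$. Every contracted vertex in the big component lies in a vortex and is not a node. We turn this into a near embedding of $G$.

First, for each contracted vertex that is an apex, make its neighbours apices and remove it from the apex set. It then lies outside the big component. Next, add $A_1$ to the apex set. Finally, consider a contracted vertex $v$ in a vortex. In every bag containing $v$, replace $v$ by its non-apex neighbours, and put the piece represented by $v$ into one of these bags. Each such neighbour already shared a bag with $v$. So we obtain a path-decomposition, and the adhesion grows by a factor of at most $2a_1+1$.

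Property N3 also carries over. If $X\subseteq V(G)$ has image $X^*$ in $G^*$, then the big component of $G^*-X^*$ expands to a connected subgraph of $G-X$ with more than $q$ vertices. So it lies in the big component of $G-X$.

We have obtained an $(a,w)$-near embedding of $G$ whose nodes and flap vertices belong to $V(G^*)\setminus R$. The constant $a$ depends only on $a_1$ and $a_2$. We choose $k$ so that $w$ is as large as Theorem~\ref{thm:vortex} requires, and that theorem provides $U$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Take $U$ from Lemma~\ref{lem:U}. Obtain $U'$ from $U$ by removing $Z$ and all pieces that meet $Z$. For small $\delta$, this removes at most $q|Z|\leq|U|/100$ vertices. Thus $|U'|\geq0.99|U|$ and $|N(U')|\leq0.02|U|$.

Every vertex of $U'$ is a node of the first embedding that lies on no cuff and has at most $t-4$ neighbours in $A_1$. We count the edges with an end in $U'$.
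\begin{itemize}[itemsep=0pt]
\item At most $(t-4)|U'|$ go to $A_1$.
\item At most $3(|U'|+|N(U')|+a_1)$ join two nodes, by Euler's formula.
\item At most $3|N(U')|$ go to flaps, since a vertex of a flap is adjacent to at most three nodes.
\end{itemize}
The total is at most $(t-1)|U'|+6|N(U')|+3a_1<t|U'|$. By Observation~\ref{obs:sparse}, $U'$ contains an island. This island is disjoint from $Z$, a contradiction.
\end{proof}

\section{Linearly many islands}\label{sec:global}

Let $k\geq1$ and $\delta(q)$ be given by Theorem~\ref{thm:local}. The reduction to unbreakable graphs follows the recursive splitting method of Kawarabayashi and Thorup \cite{KT}.

\begin{observation}\label{obs:split}
Let $y\geq k$. If a graph with at least $4y$ vertices is not $(3y,k)$-unbreakable, then it has a separation $(X^-,X^+)$ of order at most $k$ with $|X^-\setminus X|\geq y$ and $|X^+\setminus X|\geq y$.
\end{observation}

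Indeed, let $X$ witness that the graph is not unbreakable. For one side, take a component of $G-X$ with at least $y$ vertices if there is one. Otherwise take a union of components with between $y$ and $2y$ vertices.

\begin{lemma}\label{lem:bounded}
There is $n_0$ such that no graph in $\G$ with at least $n_0$ vertices has a percolating set of size at most $2k$.
\end{lemma}

\begin{proof}
Let $Z$ be such a set in $G$. Call $U\subseteq V(G)\setminus Z$ a \emph{part} if $|N(U)|\leq2k$. The set $V(G)\setminus Z$ is a part. No part contains an island, so $N(U)$ percolates in $G[N[U]]$ for every part $U$.

Let $y>4k$, and let $U$ be a part with more than $4y+2k/\delta(3y)$ vertices. By Theorem~\ref{thm:local}, $G[N[U]]$ is not $(3y,k)$-unbreakable. Take a separation from Observation~\ref{obs:split}. We may assume that $X^-\setminus X$ contains at most $k$ vertices of $N(U)$. Then $U'=U\cap(X^-\setminus X)$ is a part, with $|U'|\geq y-k$ and $|U\setminus U'|\geq y-2k>2k$.

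Since $y$ is arbitrary, a sufficiently large $G$ has parts $U_0\subseteq\dots\subseteq U_s$ with $s\geq\varphi_{2k}(0)$ and $|U_{i+1}|>|U_i|+2k$ for all $i<s$. Apply Lemma~\ref{lem:window} to the separations $(N[U_i],V(G)\setminus U_i)$, with $G'=G$, $A=\emptyset$, $p=0$, $e=2k$, and $\Lambda=V(G)$. The resulting window lies in $U_s$ and contains the non-empty set $U_{i+5}\setminus N[U_i]$. Its neighbours outside it all lie in $Y\cup Y'$. So it is an island disjoint from $Z$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $y=\max\{n_0,k\}$, $\delta=\delta(3y)$, $n_1=4y+4k/\delta$, and $\varepsilon=\min\{1/n_1,\delta/2\}$. We show by induction on $n\geq y$ that every percolating set $Z$ of an $n$-vertex graph $G\in\G$ satisfies
\[
|Z|\geq2k+\varepsilon n .
\]
For $n\leq n_1$ this follows from Lemma~\ref{lem:bounded}. If $n>n_1$ and $G$ is $(3y,k)$-unbreakable, then Theorem~\ref{thm:local} gives $|Z|\geq\delta n\geq2k+\varepsilon n$.

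Otherwise take a separation $(X^-,X^+)$ from Observation~\ref{obs:split}. The set $(Z\cap X^-)\cup X$ percolates in $G[X^-]$, and $(Z\cap X^+)\cup X$ percolates in $G[X^+]$. Both graphs have at least $y$ and fewer than $n$ vertices. Adding the two inductive bounds gives $|Z|+2k\geq4k+\varepsilon n$, as required.

In a non-null graph with $n<y$ vertices, a percolating set has at least $1\geq\varepsilon n$ vertices. So every percolating set of every $G\in\G$ has at least $\varepsilon|V(G)|$ vertices. Proposition~\ref{prop:DN} completes the proof.
\end{proof}

\end{document}
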